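\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\let\Re\undefined\let\Im\undefined
\DeclareMathOperator{\Re}{Re}\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\A}{\mathbb{A}}\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fo}{\mathfrak{o}}\newcommand{\fc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}\newcommand{\dx}{d^{\times}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The fifth moment in the full conductor]{The Fifth Moment of $\mathrm{PGL}_2$ $L$-functions: Lindel\"of on Average in the Full Conductor}
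\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field. We prove that the fifth moment of $L(1/2,\pi)$, over the cuspidal representations of $\mathrm{PGL}_2/F$ with conductor dividing $\q$ and Archimedean conductor at most $T$, is $O((N(\q)T)^{1+\eps})$. The bound is unconditional, and $F$, $\q$ and the Archimedean types are arbitrary. It gives $L(1/2,\pi)\ll C(\pi)^{1/5+\eps}$ in the full analytic conductor. The proof combines a reciprocity formula for the fourth moment, local weights that make a newform sieve unnecessary, and an eighth-moment bound over all conductors.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
For the representations of $\mathrm{PGL}_2$ of a given conductor, a sharp bound for the fourth moment of $L(1/2,\pi)$ recovers convexity. The fifth moment is the first one that goes further. It can be reached by summing over $n\leq q^{1/2}$ in the schematic relation
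\begin{equation}\label{schem}
\sum_{\pi\text{ level }q}\lambda_\pi(n)L(1/2,\pi)^4\ \rightsquigarrow\ \frac{q}{\sqrt n}+\sqrt{\frac qn}\sum_{\sigma\text{ level }n}\lambda_\sigma(q)L(1/2,\sigma)^4 .
\end{equation}
Let $\vartheta\leq7/64$ be an exponent toward the Ramanujan conjecture. The earlier results fall into two groups.
\begin{itemize}
\item[\textbf{(1)}] \textbf{Over $\mathbb{Q}$.} At prime level $q$, K{\i}ral and Young \cite{KY21} (small holomorphic weights) and Blomer and Khan \cite[Theorem~3]{BK19} (Maass forms) bounded the fifth moment by $q^{1+\vartheta+\eps}$. Blomer, Humphries, Khan and Milinovich \cite[Corollary~3]{BHKM20} reduced this to $q^{1+\vartheta/3+\eps}$. Khan \cite{Kha20} obtained a bound in the weight aspect which is sharp under the Ramanujan conjecture.
\item[\textbf{(2)}] \textbf{Over number fields.} Yang \cite[Theorem~E]{Yan25} proved the bound
\begin{equation}\label{yang}
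N(\q)^{1+\vartheta+\eps}\,T^{5/2+\eps}
\end{equation}
when $F$ is totally real, $\q$ is squarefree or a prime power, and the forms are spherical at infinity with Archimedean conductor at most $T$. Prime levels over any number field, with bounded spherical parameters, are treated in \cite[Corollary~1.11]{Yan26}.
\end{itemize}
We remove $\vartheta$ from \eqref{yang}, replace $5/2$ by $1$, and drop the restrictions on the field, the level and the Archimedean type.

\subsection{The Fifth Moment}
Let $F$ be a number field. Write $\mathcal F_{\mathrm{cusp}}(\q)$ for the set of cuspidal representations of $\mathrm{PGL}_2/F$ whose conductor divides $\q$.

\begin{thmx}\label{A}
Let $\q$ be a nonzero integral ideal, let $Q_v\geq1$ for $v\mid\infty$, and put $Q=N(\q)\prod_{v\mid\infty}Q_v$. For every $\eps>0$,
\[
\sum_{\substack{\pi\in\mathcal F_{\mathrm{cusp}}(\q)\\ C_v(\pi)\leq Q_v,\ v\mid\infty}}L(1/2,\pi)^5\ll_{F,\eps}Q^{1+\eps}.
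\]
Hence the sum over $\pi\in\mathcal F_{\mathrm{cusp}}(\q)$ with $C_\infty(\pi)\leq T$ is $O_{F,\eps}((N(\q)T)^{1+\eps})$.
\end{thmx}
See \S\ref{s8} for the proof. This is the bound that the Lindel\"of hypothesis predicts. The central values are nonnegative, so we may drop all terms but one.

\begin{cor}\label{sub}
Every cuspidal representation $\pi$ of $\mathrm{PGL}_2/F$ satisfies
\[L(1/2,\pi)\ll_{F,\eps}C(\pi)^{1/5+\eps}.\]
\end{cor}

\begin{remark}
In this generality the previous exponent was $\frac5{24}+\frac{\vartheta}{12}=0.2174\ldots$, from \cite[Theorem~B]{Yan26}. At prime level over $\mathbb Q$ it was $\frac15+\frac\vartheta{15}$, from \cite{BHKM20}. The Weyl exponent $1/6$ is known for special families; see for instance \cite{PY20}. In general it would follow from a sharp sixth moment, which we do not prove.
\end{remark}

\subsection{An Eighth Moment over All Conductors}
Let $d\mu_\pi$ be the harmonically weighted measure on the generic spectrum, cuspidal and Eisenstein, defined in \S\ref{nota}. The dual side of \eqref{schem} is controlled by the following estimate.

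\begin{thmx}\label{B}
For every $\eps>0$, uniformly in $1/2\leq\Re s\leq3/4$,
\[\int|L(s,\pi)|^8\,C(\pi)^{-2-\eps}\,d\mu_\pi\ll_{F,\eps}|s|^{O_{F,\eps}(1)}.\]
\end{thmx}
See \S\ref{s7} for the proof. A sixth-moment bound over $\mathbb Q$, sharp in the level, is \cite[Theorem~2]{BHKM20}.

\subsection{The Method}
\subsubsection{Removing $\vartheta$}
After the sum over $n$, the dual side of \eqref{schem} runs over all $\sigma$ of conductor at most $q^{1/2}$. We separate $\lambda_\sigma(q)$ from $L(1/2,\sigma)^4$, as in \cite{BHKM20}. With an eighth moment, Cauchy--Schwarz requires only the mean square of $\lambda_\sigma(q)$. Weil's bound is just strong enough for this.

Theorem~\ref{B} uses the switch from the level to the complementary divisor, due to Deshouillers and Iwaniec \cite[\S8]{DI82}. We first enlarge the level by positivity and then iterate, as in \cite{DI82,HB95}. Two large Eisenstein terms cancel, as in \cite{BHKM20}. The switch also raises the Archimedean conductor, so the iteration closes only if the level is an idele. For this we use a smooth family of analytic newvector projectors, in the sense of \cite{MV10,JN19}.

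\subsubsection{Reciprocity}
We use the form of \eqref{schem} twisted by the root number, which goes back to Kuznetsov, Motohashi \cite{Mot03} and Blomer, Li and Miller \cite{BLM19}. The twist does not affect nonzero central values. It makes the geometric test functions non-oscillatory, and this is the source of the sharp Archimedean exponent.

\subsubsection{General levels}
A newform sieve, such as that of \cite[\S15]{Yan25}, produces dual forms that are highly ramified at $\q$. Theorem~\ref{B} is too weak for these. We use instead local weights for which old and new forms satisfy the same functional equation (Lemma~\ref{fe}). At the primes that exactly divide $\q$, one further positive term cancels the leading part of the dual weight (Lemma~\ref{findual}).

\subsection{Structure of the Paper}
Part 1 proves the global identities. Part 2 estimates the local weights and their dual transforms. Part 3 contains a density estimate and the proofs of Theorems~\ref{B} and~\ref{A}.

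\subsection{Notation}\label{nota}
\subsubsection{Fields, groups and characters}
Let $\A$, $D_F$ and $N$ be the adele ring, the absolute discriminant and the absolute norm of $F$. Put $G=\mathrm{PGL}_2$ and
\[n(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y&\\&1\end{pmatrix},\qquad w'=\begin{pmatrix}&-1\\1&\end{pmatrix}.\]
At a finite place we write $\fo,\fp,\varpi$ for the integers, the maximal ideal and a uniformizer, and we put $p=N(\fp)$ and $\zeta_v(1)=(1-1/p)^{-1}$. The groups $\fo$, $\fo^\times$ and $K_v=G(\fo)$ have volume one. For $g=n(x)a(y)w'n(x')$ we have $dg=(1+1/p)^{-1}|y|_v^{-1}dx\,\dx y\,dx'$. At infinity we use this formula without the first factor, and we put $\theta=y\partial_y$. A \emph{$\theta$-derivative} is a derivative by a monomial in $\theta$ and $\bar\theta$.

Local Whittaker models and $\gamma$-factors refer to characters $\psi_v$ that are unramified for $v<\infty$ and equal to $e^{2\pi i\operatorname{Tr}x}$ for $v\mid\infty$. There is an idele $\delta$ with $|\delta|=D_F^{-1}$ such that $\prod_v\psi_v(\delta_vx_v)$ is trivial on $F$. For a quasi-character, $|\chi|=|\cdot|^{\Re\chi}$. We write
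\[\widehat\phi(\chi)=\int\phi(y)\chi^{-1}(y)\,\dx y,\qquad\phi(y)=\int_{\Re\chi=\kappa}\widehat\phi(\chi)\chi(y)\,d\chi .\]

\subsubsection{Automorphic data}
Global $L$-functions are finite Euler products. Let $\fc(\pi)$, $c(\pi_v)$, $\epsilon_v(\pi)$ and $C(\pi)=\prod_vC_v(\pi)$ denote the conductor, its exponents, the local root numbers and the analytic conductor. Put $\pi_\lambda=|\cdot|^\lambda\boxplus|\cdot|^{-\lambda}$.

Up to fixed positive constants, $d\mu_\pi$ gives a cuspidal $\pi$ the mass $L(1,\pi,\Ad)^{-1}$. For $\xi$ in a set of representatives of the unitary Hecke characters modulo norm twists, it gives $\xi|\cdot|^{it}\boxplus\xi^{-1}|\cdot|^{-it}$ the density $|L(1+2it,\xi^2)|^{-2}dt$.

Let $\vartheta(\pi_v)$ be the absolute real part of the inducing exponent of a principal series, and $0$ otherwise. Put $\omega_v(\pi)=L_v(1,\pi,\Ad)$ and $\omega_v^+=(1+1/p)\omega_v$ for $v<\infty$, and $\omega_v=\omega_v^+=1$ for $v\mid\infty$. Local inner products are taken in the Kirillov model $L^2(F_v^\times,\dx y)$. The spherical vector with $W^\circ(1)=1$ has $\|W^\circ\|^2=\omega_v^+$.

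For $v\mid\infty$, $\pi_v$ is a constituent of some $\xi\boxplus\xi^{-1}$. Define $\nu=\nu(\pi_v)$ by $\theta\xi=\nu\xi$. Then $C(\pi_v)\asymp1+|\nu^2|_v$.

We use the convexity bound and the following facts about the spectrum.
\begin{enumerate}
\item[(F1)] $\vartheta(\pi_v)\leq7/64$ at all places \cite{BB11}.
\item[(F2)] $\prod_{v<\infty}(1+|\lambda_\pi(\fp)|^2p^{-1-\eps})\ll C(\pi)^\eps$, and $L(1,\pi,\Ad)\ll C(\pi)^\eps$ for cuspidal $\pi$; see \cite{Li10} and \cite[\S3]{HT23}.
\item[(F3)] $L(1/2,\pi)\geq0$. For cuspidal $\pi$ this is \cite{Guo96}, and otherwise the value is an absolute square.
\end{enumerate}

\subsubsection{Conventions}
Implied constants may depend on $F$, on $\eps$, and on the arbitrarily large exponent $A$. A bounded factor for each prime divisor of an ideal $\mathfrak a$ is absorbed into $N(\mathfrak a)^\eps$.

\part{Global Identities}
\section{The Kuznetsov Formula in Mellin Form}\label{s2}
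\subsection{The Relative Trace Formula}
For $f_v\in C_c^\infty(G(F_v))$ put
\begin{gather*}
\Delta_v(f_v)=\int f_v(n(x))\psi_v(x)\,dx,\qquad J_{\pi_v}(f_v)=\omega_v^+\sum_W(\pi_v(f_v)W)(1)\overline{W(1)},\\
\mathcal O_v(f_v;y)=|y|_v^{-1/2}\iint f_v(n(x)a(y)w'n(x'))\psi_v(x+x')\,dx\,dx',
\end{gather*}
where $W$ runs over an orthonormal basis. Take the Whittaker coefficient of the automorphic kernel of $f=\otimes f_v$ in both variables. The Bruhat decomposition, the spectral expansion \cite{GJ79} and the Rankin--Selberg formula for the Petersson norm \cite[Lemma~2.2.3]{MV10} give the standard identity
\begin{equation}\label{rtf}
c_F\prod_v\Delta_v(f_v)+\sum_{\xi\in F^\times}\prod_v\mathcal O_v(f_v;\delta_v^2\xi)=\int\prod_vJ_{\pi_v}(f_v)\,d\mu_\pi .
\end{equation}
We normalize $d\mu_\pi$ so that \eqref{rtf} holds.

We may replace $f(g)$ by $f(a(y_1)^{-1}ga(y_2))$ and integrate against $\Psi_1(y_1)\Psi_2(y_2)$, where $\Psi_i\in C_c^\infty$, at some or all of the places. We call this the \emph{weighted formula}. In it $J_{\pi_v}(f_v)$ becomes
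\begin{equation}\label{Bdef}
\mathcal B_{\pi_v}(f_v;\Psi_1,\Psi_2)=\omega_v^+\langle\pi_v(f_v)\Psi_2,\overline{\Psi_1}\rangle .
\end{equation}

Let $\phi_v^*(y)$ be the supremum of $|\phi_v|$ on $y\fo^\times$, or on a small fixed multiplicative neighborhood of $y$ if $v\mid\infty$. Since $F^\times$ is discrete in $\A^\times$, the product formula gives, for every $\kappa$,
\begin{equation}\label{major}
\sum_{\xi\in F^\times}\prod_v|\phi_v(\delta_v^2\xi)|\ll_\kappa\prod_v\int\phi_v^*(y)|y|_v^{-\kappa}\dx y .
\end{equation}

\subsection{The Bessel Transform}
Put $\Gamma(\pi,\chi)=\gamma(1,\pi\otimes\chi^{-1})$, which is holomorphic for $\Re\chi>\vartheta(\pi)$. For $v<\infty$,
\begin{equation}\label{Gfin}
\Gamma(\pi,|\cdot|^u)=\epsilon_v(\pi)\,p^{c(\pi)(u-1/2)}\frac{L_v(u,\pi)}{L_v(1-u,\pi)},\qquad L_v(\cdot,\pi)=1\ \text{ if }c(\pi)\geq2 .
\end{equation}
For $\phi\in C_c^\infty(F_v^\times)$ define
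\begin{equation}\label{hdef}
h[\phi](\pi)=\omega_v(\pi)\int_{\Re\chi=\kappa}\widehat\phi(\chi)\Gamma(\pi,\chi)\,d\chi,\qquad\kappa>\vartheta(\pi).
\end{equation}
We extend $h$ to functions of noncompact support by a dyadic partition of unity.

\begin{lemma}\label{bessel}
For $\phi\in C_c^\infty(F_v^\times)$ there is an $f_v$ with $\Delta_v(f_v)=0$, $\mathcal O_v(f_v;\cdot)=\phi$ and $J_\pi(f_v)=h[\phi](\pi)$ for all unitary generic $\pi$.
\end{lemma}
\begin{proof}
Choose $\beta\in C_c^\infty(F_v)$ with $\widehat\beta(1)=1$, where $\widehat\beta(y)=\int\beta(x)\psi_v(xy)dx$. Put $f_v(n(x)a(y)w'n(x'))=\beta(x)|y|_v^{1/2}\phi(y)\beta(x')$, and $f_v=0$ off the big cell. Insert the Mellin expansion of $\phi$ in $(\pi(f_v)W)(1)$ and apply the local functional equation \cite{JL70}. This gives $\omega_v^+(\pi(f_v)W)(1)=\int W(a(y))k(y)\dx y$, where
\[k(y)=\omega_v\widehat\beta(y)|y|_v^{1/2}\int_{\Re\chi=1/2}\widehat\phi(\chi)\Gamma(\pi,\chi)\chi^{-1}(y)\,d\chi .\]
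The sum over the basis is $k(1)=h[\phi](\pi)$.
\end{proof}

\begin{lemma}\label{dyadic}
Let $v\mid\infty$, let $\pi$ be unitary generic, and put $\mathbf D=\theta^2+4\pi^2y$. Then $h[\mathbf D\phi]=\nu^2h[\phi]$ and $h[\overline{\mathbf D}\phi]=\bar\nu^2h[\phi]$. If $\phi$ is supported on $|y|_v\asymp Y$ and has bounded $\theta$-derivatives, then for fixed $\kappa\geq\vartheta(\pi)+\eps$,
\[h[\phi](\pi)\ll C(\pi)^{-1/2}\Big(\frac{C(\pi)}Y\Big)^{\kappa}\Big(1+\frac{C(\pi)}{1+Y}\Big)^{-A}.\]
\end{lemma}
\begin{proof}
Let $\iota(y)=y$ and $\theta\chi=u\chi$. The recursion for the Gamma function gives $2\pi i\,\gamma(1,(\chi\iota)^{-1})=-u\gamma(1,\chi^{-1})$. Since $\Gamma(\pi,\chi)=\gamma(1,\xi\chi^{-1})\gamma(1,\xi^{-1}\chi^{-1})$, we obtain
\[u^2\Gamma(\pi,\chi)+4\pi^2\Gamma(\pi,\chi\iota)=\nu^2\Gamma(\pi,\chi).\]
This is the first identity. The second follows in the same way, because $\pi$ is unitary. By Stirling's formula, $\Gamma(\pi,\chi)\ll C(\pi)^{\kappa-1/2}C(\chi)^{O(1)}$ on $\Re\chi=\kappa$, while $\widehat\phi(\chi)\ll Y^{-\kappa}C(\chi)^{-A}$. This proves the bound with $A=0$. Apply it to $\mathbf D^j\phi$ for the general case.
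\end{proof}

\subsection{Spherical Weights}
Let $v<\infty$ and $\kappa_0=\mathcal O_v(\mathbf 1_{K_v};\cdot)$. Then $\kappa_0=1$ on $\fo^\times$,
\[\kappa_0(y)=p^{-j}\int_{|x|_v=p^j}\psi_v(x+y/x)\,dx\qquad(|y|_v=p^{2j},\ j\geq1),\]
and $\kappa_0=0$ elsewhere. Weil's bound gives $\kappa_0(y)\ll|y|_v^{-1/4}$. We set $h[\kappa_0]=J_\pi(\mathbf 1_{K_v})=\mathbf 1_{c(\pi)=0}$. For $k\geq1$ put
\[\kappa_k=\mathbf 1_{|y|_v=p^{-k}}-p^{-1}\mathbf 1_{|y|_v=p^{2-k}}.\]
Taking residues in \eqref{hdef} and \eqref{Gfin} gives $h[\kappa_k]=\lambda_\pi(\fp^k)\mathbf 1_{c(\pi)=0}$.

For $H(\pi)=\sum_ka_k\lambda_\pi(\fp^k)$, put $\phi_H=\sum_ka_k\kappa_k$ and $A_H(X)=\sum_ka_kX^k$. Then $h[\phi_H]=H\mathbf 1_{c(\pi)=0}$. The Mellin transform of $\kappa_0$ is expressed by squares of Gauss sums, and we find
\begin{equation}\label{sph}
\widehat\phi_H(\chi)=\begin{cases}\zeta_v(1)a_0\,\epsilon(1,\chi)^2,&\chi\text{ ramified},\\[2pt]\dfrac{\zeta_v(1)a_0}{pX^2}+\Big(1-\dfrac1{pX^2}\Big)A_H(X),&\chi\text{ unramified},\ X=\chi(\varpi)^{-1}.\end{cases}
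\end{equation}
If $H(X)$ denotes the value at the Satake parameters $X^{\pm1}$, then
\begin{equation}\label{refl}
A_H(X)=(1-X^{-2})H(X)+X^{-2}A_H(1/X).
\end{equation}
This identity determines $A_H$ among the functions holomorphic on $|X|\leq1$. Put $t=p^{-s}$ and $Z=p^z$. Substitution in \eqref{refl} verifies that
\begin{align}
A_H&=\frac{(1+t^2)(1+t^4X^2)-4t^3X}{(1-t^2)^5(1-tX)^4}&&\text{for }H=L_v(s,\pi)^4,\label{A4}\\
A_H&=\frac{1-t^3X/Z}{(1-t^2)(1-t^2/Z)^2(1-tX)^2(1-tX/Z)}&&\text{for }H=L_v(s,\pi)^2L_v(s+z,\pi).\label{A3}
\end{align}

\subsection{The Kuznetsov Formula}
We use the bound $\mu\{C(\pi)\leq R\}\ll R^{2+\eps}$. It follows from Proposition~\ref{dens} with $Q=1$, whose proof does not use this subsection or \S\ref{s3}.

Suppose that $\phi_v=a_v\kappa_0+\phi_v^\flat$ for $v<\infty$, where $\phi_v^\flat$ is $\fo^\times$-invariant, and that $\phi_v=\kappa_0$ for almost all $v$. Suppose that each $\phi_v^\flat$, and each Archimedean $\phi_v$ with its $\theta$-derivatives, is $O(\min(|y|_v^2,|y|_v^{-10}))$. Then
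\begin{equation}\label{kuz}
\sum_{\xi\in F^\times}\prod_v\phi_v(\delta_v^2\xi)=\int\prod_vh[\phi_v](\pi_v)\,d\mu_\pi .
\end{equation}
Indeed, for each choice of dyadic pieces this is \eqref{rtf} and Lemma~\ref{bessel}. The sum over the pieces converges absolutely, by \eqref{major} with $\kappa=1$ on the left, and by \eqref{Gfin} and Lemma~\ref{dyadic} on the right.

\section{Reciprocity for the Fourth Moment}\label{s3}
\subsection{The Test Functions}\label{tests}
Let $\q$, $Q_v$ and $Q$ be as in Theorem~\ref{A}. We assume that $\q$ is divisible by the square of a prime. Let $S$ be the set of places dividing $\q\infty$, and let $\n$ be coprime to $\q$. Define $T_v\geq1$ by $|T_v|_v=Q_v$ for $v\mid\infty$. For unramified $\chi$ at a finite place, put
\[U=\chi(\varpi)^{-1}p^{-s}=tX,\qquad U'=1/(pU).\]
Let $\mathcal S^m$ be the space of smooth functions on $F_v$ with $\partial^\alpha\Phi(x)\ll(1+|x|)^{m-|\alpha|}$, where $|x|$ is the ordinary modulus. For $0<\Re z\leq30$ we define $\phi_v$ as follows.
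\begin{itemize}
\item If $v\notin S$ and $\fp^k\,\|\,\n$, then $\phi_v=\phi_H$ with $H=\lambda_\pi(\fp^k)L_v(s,\pi)^4$.
\item If $\fp^r\,\|\,\q$ with $r\geq1$, then $\phi_v$ is the $\fo^\times$-invariant function with
\begin{equation}\label{phir}
\widehat\phi_v(\chi)=\frac{U^{-r}}{(1-U)(1-U/Z)},\qquad|U|<1 .
\end{equation}
If $r=1$, we add to it $\phi_H$ with $H=(1+Z^{-1})L_v(s,\pi)^2L_v(s+z,\pi)$.
\item If $v\mid\infty$, then $\phi_v(y)=|y|_v^s\,|y/T_v|_v^{z_\infty}\Phi_{z_\infty}(y/T_v)$. Here $z_\infty\in\{0,z\}$ is the same for all $v\mid\infty$, and $\Phi_z\in\mathcal S^{-200}$ is the family of Lemma~\ref{param}. It is polynomial in $z$, with seminorms bounded uniformly in $T_v$.
\end{itemize}
From now on, implied constants may grow polynomially in $|z|$.

\subsection{The Dual Test Functions}
Put $\chi'=\chi^{-1}|\cdot|^{2s-1}$, and define $\phi_v^\vee$ by
\begin{equation}\label{dual}
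\widehat{\phi_v^\vee}(\chi')=\gamma(s,\chi^{-1})^4\,\widehat\phi_v(\chi),
\end{equation}
with Mellin inversion on a line slightly to the left of $\Re\chi'=\Re s$.

Let $v<\infty$ and $\phi_v=a\kappa_0+\phi_v^\flat$. For ramified $\chi$ we have $\gamma(s,\chi^{-1})^4\epsilon(1,\chi)^2=\epsilon(1,\chi')^2$. For unramified $\chi$ we have $\gamma(s,\chi^{-1})=(1-U)/(1-U')$, and $\chi\mapsto\chi'$ exchanges $U$ and $U'$. Hence $\phi_v^\vee=a\kappa_0+\phi_v^{\vee\flat}$, where $\phi_v^{\vee\flat}$ is $\fo^\times$-invariant and
\begin{equation}\label{flat}
\widehat{\phi_v^{\vee\flat}}(\chi')=\Big(\frac{1-U}{1-U'}\Big)^4\widehat\phi_v(\chi)-a\big(1+\zeta_v(1)t^2U^2\big).
\end{equation}
By \eqref{sph}--\eqref{A3} and \eqref{phir}, this is holomorphic for $1/p<|U|<|Z|$, and for all $|U|>1/p$ if $v\notin S$.

If $v\nmid\q\n\infty$, then \eqref{sph} and \eqref{A4} give $(1-U)^4\widehat\phi_v(\chi)=\zeta_v(1)(1-t^2)^{-5}P_v$, where
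\begin{equation}\label{P}
P_v=(1+t^2)\Big[(1+t^2U^2)(1+t^2U'^2)+\frac{6t^2-1-t^4}p\Big]-4t^2(U+U')\Big(1+\frac{t^2}p\Big).
\end{equation}
This is symmetric in $U$ and $U'$. Therefore $\phi_v^\vee=\phi_v$ at these places.

\begin{lemma}\label{archmel}
Let $v\mid\infty$ and $1/4\leq\Re s\leq11$. The following functions are holomorphic in the indicated strips, and the bounds hold on closed substrips:
\begin{align*}
\widehat\phi_v(\chi)&\ll Q_v^{\Re s-\Re\chi}C(\chi)^{-A},&\Re s-50&<\Re\chi<\Re s,\\
\widehat{\phi_v^\vee}(\chi')&\ll Q_v^{1-\Re s+\Re\chi'}C(\chi')^{-A},&\Re(s-z)-1&<\Re\chi'<\Re s .
\end{align*}
\end{lemma}
\begin{proof}
Rescale by $T_v$ and integrate by parts. This proves the first bound, and for $z_\infty=z$ it does so for $\Re s-50<\Re\chi<\Re(s+z)$. The second strip is $\Re s-1<\Re\chi<\Re(s+z)$, where $\gamma(s,\chi^{-1})$ is holomorphic and of polynomial growth. This settles the case $z_\infty=z$.

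If $z_\infty=0$, Tate's local functional equation writes $\gamma(s,\chi^{-1})\widehat\phi_v(\chi)$ as $Q_v^s\chi^{-1}(T_v)$ times the integral of the Fourier transform of $\Phi_0$ against $\chi|\cdot|_v^{1-s}$. This Fourier transform and its $\theta$-derivatives are bounded and rapidly decreasing. So the integral is holomorphic and rapidly decreasing for $\Re\chi>\Re s-1$.
\end{proof}

\subsection{The Reciprocity Formula}
Write $h_v=h[\phi_v]$ and $h_v^\vee=h[\phi_v^\vee]$. Put
\[\mathcal H(\pi)=\prod_{v\mid\infty}h_v(\pi_v)\prod_{v<\infty}\frac{h_v(\pi_v)}{L_v(s,\pi)^4},\qquad\mathcal M(s,z;\n)=\int L(s,\pi)^4\mathcal H(\pi)\,d\mu_\pi .\]
Define $\mathcal H^\vee$ and $\mathcal M^\vee$ in the same way from the $h_v^\vee$. Put
\[
\mathcal R(\mathcal H)=\Res_{\lambda=1-s}\frac{\zeta_F(s+\lambda)^4\zeta_F(s-\lambda)^4}{\zeta_F(1+2\lambda)\zeta_F(1-2\lambda)}\mathcal H(\pi_\lambda),\qquad
\mathcal R_0=\Res_{u=s-1}D_F^{-2u}\zeta_F(s-u)^4E(|\cdot|^u),
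\]
where $E(\chi)=\prod_{v\mid\infty}\widehat\phi_v(\chi_v)\prod_{v<\infty}\widehat\phi_v(\chi_v)L_v(s,\chi^{-1})^{-4}$.

\begin{prop}\label{recip}
Let $\Re z=30$. There are constants $c_1,c_2$ depending only on $F$ such that, as meromorphic functions in $1/2<\Re s<1$,
\[\mathcal M=\mathcal M^\vee+c_1\big(\mathcal R(\mathcal H^\vee)-\mathcal R(\mathcal H)\big)+c_2\mathcal R_0 .\]
\end{prop}
\begin{proof}
First let $10<\Re s<11$. Expand $L_v(s,\pi)^4$ at the places $v\nmid\q\n\infty$, and apply \eqref{kuz} termwise to $\phi=\otimes\phi_v$ and to $\phi^\vee=\otimes\phi_v^\vee$. The required decay follows from \eqref{flat} and Lemma~\ref{archmel}, and the expansions converge absolutely. Thus $\mathcal M=\sum_\xi\phi(\delta^2\xi)$ and $\mathcal M^\vee=\sum_\xi\phi^\vee(\delta^2\xi)$. Mellin inversion on the idele class group gives
\[\mathcal M=c\int_{\Re\chi=\Re s-2}\chi(\delta)^2L(s,\chi^{-1})^4E(\chi)\,d\chi,\]
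and the same formula for $\mathcal M^\vee$ with $\chi'$ and $E^\vee(\chi')$. By \eqref{dual} and the functional equation of $L(s,\chi^{-1})$,
\[\chi(\delta)^2L(s,\chi^{-1})^4E(\chi)=\chi'(\delta)^2L(s,\chi'^{-1})^4E^\vee(\chi').\]

Move the contour to $\Re\chi=\Re s+1$, which is the line $\Re\chi'=\Re s-2$. We use the left expression for $\Re\chi\leq\Re s-1/2$ and the right one afterwards. In these ranges $E$ and $E^\vee$ are holomorphic. By \eqref{sph}, \eqref{P} and Lemma~\ref{archmel} they are $O(C(\chi)^{-15})$, so convexity justifies the shift. The pole at $\chi=|\cdot|^{s-1}$ gives $\mathcal R_0$. There is no pole at $\chi=|\cdot|^s$, because $\widehat{\phi_v^\vee}$ vanishes there to order at least three for $v\mid\infty$ and for $\fp^2\mid\q$. Hence $\mathcal M=\mathcal M^\vee+c_2\mathcal R_0$.

We now decrease $\Re s$. For $1/2<\Re s<11$ and $v\in S$, the weights $h_v$ and $h_v^\vee$ are holomorphic in $s$. They are $O(C(\pi_v)^{-15})$ by \eqref{Gfin} and Lemmas~\ref{dyadic} and~\ref{archmel}. At $v\mid\n$ they vanish for large conductor. By \eqref{P}, the Euler product in $\mathcal R_0$ converges for $\Re s>1/2$. So only the integrals over $\pi_\lambda$ change their form. As $\Re s$ passes $1$, the poles $\lambda=\pm(1-s)$ cross the imaginary axis, near which $\zeta_F(1\pm2\lambda)$ has no zeros. The weights are even and holomorphic in $|\Re\lambda|<1/2$. The crossing therefore adds $c_1\mathcal R(\mathcal H)$ to $\mathcal M$ and $c_1\mathcal R(\mathcal H^\vee)$ to $\mathcal M^\vee$.
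\end{proof}

\part{Local Weights and Dual Transforms}
In the estimates for the dual weights we take $\eps$ small and
\begin{equation}\label{range}
\Re s=1/2+\eps,\qquad\eta=\eps^{1/2},\qquad\eta\leq\Re z\leq30 .
\end{equation}
We call $\sigma$ \emph{allowed} if it is a local component of the spectrum, or if $\sigma=\pi_\lambda$ with $|\lambda|\leq1$ and $|\Re\lambda|\leq1/2-3\eps/4$.

\section{Non-Archimedean Weights and Dual Transforms}\label{s4}
\subsection{The Spectral Weight}
For $\fp^r\,\|\,\q$, write $\alpha_v(z,\pi)$ for $h_v(\pi)$ at $s=1/2$, continued in $z$.

\begin{lemma}\label{fe}
Let $\pi$ be a local component of the spectrum. If $c(\pi)>r$, then $\alpha_v=0$. If $c(\pi)\leq r$, then $\alpha_v(z,\pi)/L_v(1/2+z,\pi)$ is entire, $\alpha_v\ll1$ for $\Re z\geq1/4$, and
\begin{equation}\label{localfe}
\gamma(1/2-z,\pi)\alpha_v(-z,\pi)=\epsilon_v(\pi)p^{rz}\alpha_v(z,\pi),\qquad\epsilon_v(\pi)\alpha_v(0,\pi)\gg1 .
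\end{equation}
\end{lemma}
\begin{proof}
Put $c=c(\pi)$ and $g(U)=\Gamma(\pi,\chi)$. Then $g(Z)=\gamma(1/2-z,\pi)$, $g(1)=\epsilon_v(\pi)$ and $g(Z)g(1/Z)=1$. If $c>r$, then $g$ is a multiple of $U^c$, and the contribution of \eqref{phir} vanishes. If $c\leq r$, then $g(U)=O(U^{r+1})$ at infinity. Moving the contour outwards shows that \eqref{phir} contributes
\[\omega_v(\pi)\,\frac{g(1)-Z^{-r-1}g(Z)}{1-Z^{-1}} .\]
This has the stated holomorphy, size and functional equation. At $z=0$ it equals $\epsilon_v\omega_v(r+1-g'(1)/g(1))$. The last factor is $r+1-c$ if $c\geq2$, at least $r-2/(p+1)$ if $c=1$, and $r-1+2(1-1/p)L_v(1/2,\pi)$ if $c=0$. In each case it is $\gg1$.

For $r=1$ the additional term is $(1+Z^{-1})L_v(1/2,\pi)^2L_v(1/2+z,\pi)\mathbf 1_{c=0}$. It has the same holomorphy, size and functional equation, and it is nonnegative at $z=0$.
\end{proof}

\subsection{The Dual Weight}
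\begin{lemma}\label{findual}
Assume \eqref{range}. Let $\sigma$ be allowed, and put $c=c(\sigma)$.
\begin{enumerate}
\item If $\fp^k\,\|\,\n$ with $k\geq1$, then $h_v^\vee(\sigma)\ll p^{-k/2+3k\eps}\mathbf 1_{c\leq k}$. Moreover $\widehat\phi_v\ll p^{-k/2+3k\eps}$ for $p^{-1-\eps}\leq|U|\leq p^{-1+\eps}$.
\item If $\fp^r\,\|\,\q$ and $c=0$, then $h_v(\sigma)\ll p^{r\eps}$ and $h_v^\vee(\sigma)\ll p^{r(1/2+\vartheta(\sigma))}$.
\item If $\fp^r\,\|\,\q$ and $c\geq1$, then $h_v^\vee(\sigma)\ll p^{r\eps}p^{-c(1-2\eps)}$. If also $\Re z\geq1+\eta$, then
\[h_v^\vee(\sigma)\ll p^{1+\eta+r\eps}p^{-c(2+\eta/3)}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
We have $h_v^\vee=a\mathbf 1_{c=0}+h[\phi_v^{\vee\flat}]$. We estimate the last term by integrating \eqref{flat} against $\Gamma(\sigma,\chi')$ on $\Re\chi'=\kappa$, that is, on the circle $|U|=p^{-1/2+\eps-\kappa}$. On each circle used below, \eqref{Gfin} gives $\Gamma(\sigma,\chi')\ll p^{c(\kappa-1/2)}$.

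(1) By \eqref{A4} and the Hecke relations, the coefficients of $H$ satisfy $a_j\ll(j+k+1)^4|t|^{|j-k|}$. Hence $A_H(X)\ll(k+1)^5|X|^k$ for $p^{-1/2}\leq|X|\leq p^{-1/2+2\eps}$. With \eqref{sph} this bounds $\widehat\phi_v$, and the choice $\kappa=1/2$ bounds $h_v^\vee$. As $X\to\infty$, \eqref{sph} and \eqref{refl} give
\[\widehat\phi_v=\zeta_v(1)a_0X^{-2}+O(X^{-3})+O(X^{k-4}).\]
So \eqref{flat} is $O(U^k)$ at infinity. If $c>k$, then $\Gamma(\sigma,\chi')$ is a multiple of $U^{-c}$, and the integral vanishes.

(2) For $h_v$, integrate on $|U|=p^{-\eps}$. For $h_v^\vee$, take $\kappa=\vartheta(\sigma)+\eps$. On that circle \eqref{flat} is $O(|U|^{-r})$.

(3) Here $\Gamma(\sigma,\chi')$ has no pole with $\kappa>-1/2$. On $|U|=p^{-\eps}$ we have $\kappa=-1/2+2\eps$, and \eqref{flat} is $O(p^{r\eps})$. This gives the first bound, which implies the second if $c=1$.

Let $c\geq2$ and $\Re z\geq1+\eta$. Take $|U|=p^{1+\eta/2}$, so that $\Gamma(\sigma,\chi')\ll p^{-c(2+\eta/3)}$. It suffices to show that \eqref{flat} is $O(p^{1+\eta})$ on this circle. If $r\geq2$, it is $O(|U|^{3-r})$. If $r=1$, then \eqref{sph}, \eqref{A3} and \eqref{phir} give
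\[\widehat\phi_v=\frac1{1-U/Z}\Big[\frac1{U(1-U)}+\frac{1+O(1/p)}{(1-U)^2}\Big]+O\Big(\frac1{p^2|U|^2}\Big).\]
The leading terms in the bracket add up to $U^{-1}(1-U)^{-2}$. Hence $\widehat\phi_v\ll p^{-1}|U|^{-2}$, and \eqref{flat} is $O(|U|^2/p)=O(p^{1+\eta})$.
\end{proof}

\section{Archimedean Weights and Dual Transforms}\label{s5}
Fix $v\mid\infty$ and write $T=T_v$.

\subsection{The Spectral Weight}
Put $\mathcal W_v(\pi)=(1+|\nu|^4/T^2)^{-100}$. Then $\mathcal W_v\gg1$ for $C(\pi)\leq Q_v$, and $\mathcal W_v\ll(1+C(\pi)/Q_v)^{-100}$.

\begin{lemma}\label{param}
Fix $K\geq1$. There is a family $\Phi_z\in\mathcal S^{-200}$, polynomial in $z$ and with seminorms bounded uniformly in $T\geq1$, with the following property. For $0\leq\Re z\leq30$ and every local component $\pi$ of the spectrum, the function $\phi(y)=|y|_v^{1/2}|y/T|_v^z\Phi_z(y/T)$ satisfies
\[h[\phi](\pi)=\mathcal W_v(\pi)\big(Q_v^{-z}\gamma(1/2-z,\pi)+O_K(T^{-K}C(\pi)^{30})\big).\]
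\end{lemma}
\begin{proof}
Put $b=1/2+z$. By Lemma~\ref{dyadic}, $h$ is defined on functions whose $\theta$-derivatives are $O(|y|_v^{\Re b})$, and it takes them to $O(C(\pi)^{\Re b-1/2})$. We have $h[|\cdot|_v^b]=\gamma(1-b,\pi)$. To see this, split $|y|_v^b$ smoothly at $|y|_v=1$. The Mellin transforms of the two parts continue to opposite meromorphic functions, with one simple pole at $\chi=|\cdot|_v^b$. The two integrals \eqref{hdef} lie on opposite sides of this pole, and their sum is the residue $\Gamma(\pi,|\cdot|_v^b)$.

Let $\mathbf P=(1+\mathbf D\overline{\mathbf D}/T^2)^{100}$, so that $h[\phi]=\mathcal W_v\,h[\mathbf P\phi]$. In the variable $x=y/T$ we have $|y|_v^{-b}(\mathbf D/T)|y|_v^b=4\pi^2x+T^{-1}(\theta+b)^2$. Hence
\[|y|_v^{-b}\,\mathbf P\,|y|_v^b=P_0+T^{-1}\mathbf E,\qquad P_0=(1+16\pi^4|x|^2)^{100}.\]
Here $\mathbf E$ is polynomial in $z$ and maps $\mathcal S^m$ to $\mathcal S^{m+200}$ uniformly in $T$. Put
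\[\Phi_z=P_0^{-1}\sum_{0\leq j<K}(-T^{-1}\mathbf EP_0^{-1})^j\,1 .\]
Then $(P_0+T^{-1}\mathbf E)\Phi_z=1+T^{-K}\Phi'$, with $\Phi'$ bounded in $\mathcal S^0$. Thus $\mathbf P\phi=Q_v^{-z}|y|_v^b(1+T^{-K}\Phi'(y/T))$, and the lemma follows.
\end{proof}

\subsection{The Dual Weight}
\begin{lemma}\label{archdual}
Assume \eqref{range}, with $s$ bounded. For a local component $\sigma$ of the spectrum,
\[h_v^\vee(\sigma)\ll Q_v^{1/2+\vartheta(\sigma)}C(\sigma)^{-1-\Re z+2\eps}.\]
For allowed $\sigma=\pi_\lambda$ we have $h_v(\sigma)\ll Q_v^\eps$ and $h_v^\vee(\sigma)\ll Q_v$.
\end{lemma}
\begin{proof}
The last two bounds follow from \eqref{hdef} with $\kappa=1/2$ and Lemma~\ref{archmel}. The same lemma shows that, on $|y|_v\asymp Y$, the $\theta$-derivatives of $\phi_v^\vee$ are
\[\ll Q_v^{1/2-\eps}\min\big((Q_vY)^{1/2},\,(Q_vY)^{-1/2-\Re z+2\eps}\big).\]
Multiply by the bound of Lemma~\ref{dyadic} and sum over dyadic $Y$. For $Y\leq1$ that bound is $Y^{-\vartheta(\sigma)-\eps}C(\sigma)^{-A}$, and the sum is dominated by $Y\asymp1/Q_v$. For $Y>1$ it is $C(\sigma)^{-1/2}\min(C(\sigma)/Y,Y/C(\sigma))^A$, and the sum is dominated by $Y\asymp C(\sigma)$.
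\end{proof}

\subsection{Projectors with a Variable Level}
Lift $g\in G(F_v)$ near $1$ to $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(F_v)$ near $1$, and use the coordinates $(a,b,c)$. Fix a nonzero $u_v\geq0$ in $C_c^\infty(F_v^\times)$, supported near $1$.

\begin{lemma}\label{proj}
There is a smooth compactly supported function $\Xi$ on $F_v^4$ such that, for $\ell\in F_v^\times$, the functions
\[f_\ell(g)=\Xi(a,b,c/\ell,\ell),\qquad f'_\ell(g)=\Xi(a,b,\ell,c/\ell)\]
are supported near $1$ and have the following properties for every unitary generic $\pi$.
\begin{enumerate}
\item $\pi(f_\ell)\geq0$, and $\langle\pi(f_\ell)u_v,u_v\rangle\gg|\ell|_v$ if $|\ell|_vC(\pi)\leq1$.
\item $\|\pi(f_\ell)\|+\|\pi(f'_\ell)\|\ll|\ell|_v(1+|\ell|_vC(\pi))^{-A}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\beta\geq0$ be a bump function with small support near $(1,0,0)$, and put $\beta_\ell(g)=\beta(a,b,c/\ell)$. Let $\rho\geq0$ be a smooth cutoff on $F_v$, equal to $1$ for $|\ell|_v\leq1$. Put $f_\ell=\rho(\ell)|\ell|_v^{-1}\beta_\ell*\beta_\ell^*$. In the coordinates $(a,b,r)$ with $c=\ell r$, the group law is smooth in all variables and in $\ell$, including $\ell=0$. The Haar measure is a multiple of $|\ell|_v|a|_v^{-1}da\,db\,dr$. So $f_\ell$ has the stated form.

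(1) Positivity is clear. In the Kirillov model the Borel subgroup acts independently of $\pi$. The lower nilpotent element acts by $(2\pi iy)^{-1}(\nu^2-1/4-\theta^2+\theta)$, and its conjugate acts likewise at a complex place. If $|\ell|_vC(\pi)\leq1$ and the support of $\beta$ is small enough, it follows that $\|\pi(g)u_v-u_v\|\leq\|u_v\|/2$ on the support of $\beta_\ell$. Hence $\|\pi(\beta_\ell^*)u_v\|\gg|\ell|_v$.

(2) Both functions are uniformly smooth in $(a,b,c/\ell)$ and have $L^1$-norm $O(|\ell|_v)$. The standard left-invariant vector fields are $a\partial_b$, $a\partial_a-b\partial_b+c\partial_c$ and $b\partial_a+d\partial_c$. Only the last costs a factor $|\ell|^{-1}$, and it occurs to first order in the Casimir operator. Apply powers of the Casimir operator, whose eigenvalue is $\nu^2-1/4$.
\end{proof}

\part{Moment Estimates}
\section{A Density Estimate}\label{s6}
Let $\q$, $Q_v$ and $Q$ be as in Theorem~\ref{A}, and put $Q_v=p^r$ for $\fp^r\,\|\,\q$. Define
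\[\Theta(\sigma)=\prod_{v\mid\infty}Q_v^{\vartheta(\sigma_v)}\prod_{v\mid\q,\ c(\sigma_v)=0}Q_v^{\vartheta(\sigma_v)}.\]

\begin{prop}\label{dens}
Let $\fl$ be an integral ideal, let $R_v\geq1$ for $v\mid\infty$, and put $R=\prod R_v$. Then
\[\int_{\fc(\sigma)=\fl,\ C_v(\sigma)\leq R_v\,(v\mid\infty)}\Theta(\sigma)^2\,d\mu_\sigma\ll(QRN(\fl))^\eps\big(RN(\fl)+(QR)^{1/2}\big).\]
\end{prop}
\begin{proof}
We may fix the set of Archimedean places at which $\sigma$ is not tempered. We use \eqref{rtf}, weighted at infinity. All the local spectral factors below are nonnegative, and on our family their product is $\gg(QN(\fl))^{-\eps}\Theta^2$. Let $I_v$ be the local integral in \eqref{major} for the orbital integral, with $\kappa=1/4+\eps$.

If $\fp^c\,\|\,\fl$ with $c\geq1$, take $f_v=\mathbf 1_{K_0(\fp^c)}/\Vol(K_0(\fp^c))$. The newvector shows that $J_{\sigma_v}\gg1$. We have $\Delta_v\ll p^c$ and $\mathcal O_v\ll p^c|\kappa_0|\mathbf 1_{|y|_v\geq p^{2c}}$, so $I_v\ll1$ by Weil's bound.

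If $\fp^r\,\|\,\q$ and $\fp\nmid\fl$, take the spectral weight $1+\lambda_\sigma(\fp^r)^2\geq p^{2r\vartheta(\sigma_v)}$. By Lemma~\ref{bessel} it is realized with $\Delta_v=2$ and $\mathcal O_v=2\kappa_0+\sum_{j=1}^r\kappa_{2j}$. So $I_v\ll Q_v^{1/2+2\eps}$. At the other finite places take $f_v=\mathbf 1_{K_v}$, for which $I_v=1+O(p^{-1-2\eps})$.

Let $v\mid\infty$. If $n(x)a(y)w'n(x')$ lies in a fixed compact set, then $1$, $|x|_v$, $|x'|_v$ and $|xx'-y|_v$ are all $O(|y|_v^{1/2})$. These $(x,x')$ have measure $O(|y|_v^{1/2})$. Thus $\mathcal O_v\ll\|f_v\|_\infty$, and $\mathcal O_v$ is supported on $|y|_v\gg1$.

At a tempered place take $f_v=R_vf_\ell$ with $|\ell|_v=1/R_v$, and $\Psi_1=\Psi_2=u_v$. Lemma~\ref{proj} gives $\mathcal B_{\sigma_v}\gg1$. The support condition becomes $|y|_v\gg R_v^2$. So $\Delta_v\ll R_v$ and $I_v\ll R_v^{1/2}$.

At a non-tempered place take $f_v=\beta*\beta^*$, where $\beta\geq0$ is fixed and bi-invariant under the connected maximal compact subgroup. Take $\Psi_i(y)=Q_v^{1/2}u_v(T_vy)$. The invariant unit vector is a $K$-Bessel function, and is $\gg|y|_v^{1/2-\vartheta(\sigma_v)}$ on the support of $\Psi_i$. Hence $\mathcal B_{\sigma_v}\gg Q_v^{2\vartheta(\sigma_v)}$. After conjugating by $a(y_i)$, we find $\Delta_v\ll1$ and $\mathcal O_v\ll\mathbf 1_{|y|_v\gg Q_v^{-2}}$. So $I_v\ll Q_v^{1/2+2\eps}$.

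Multiply the bounds for $\Delta_v$, and those for $I_v$.
\end{proof}

\section{The Eighth Moment}\label{s7}
Call $b>1$ \emph{admissible} if $\int|L(s,\pi)|^8C(\pi)^{-1-b}d\mu_\pi\ll|s|^{O(1)}$ for $1/2\leq\Re s\leq3/4$. By convexity, large $b$ are admissible. We fix an admissible $b$ and prove that
\begin{equation}\label{step}
\int_{C(\pi)\leq R}|L(s,\pi)|^8\frac{d\mu_\pi}{C(\pi)}\ll R^{2b/(1+b)+O_b(\eps)}|s|^{O_{b,\eps}(1)}.
\end{equation}
Then every exponent larger than $2b/(1+b)$ is admissible. The infimum $b_0$ of the admissible exponents thus satisfies $b_0\leq2b_0/(1+b_0)$. Hence $b_0=1$, which is Theorem~\ref{B}.

By convexity we may assume that $R$ is large and $|s|\leq R^\eps$, and we may omit the set $\mathcal E=\{\pi_{it}:|t|\leq R^{3\eps}\}$, which has measure $R^{O(\eps)}$. Put $P=R^{2b/(1+b)}$.

\subsection{Reduction to Dirichlet Polynomials}
Put
\[D(s,\pi)=\prod_{p>2000}(1+4\lambda_\pi(\fp)p^{-s})=\sum_\fm d(\fm)\lambda_\pi(\fm)N(\fm)^{-s}.\]
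The local factors of $L(s,\pi)^4/D(s,\pi)$ at $p>2000$ have no linear term. By (F1) and (F2), the Dirichlet series of this quotient converges absolutely for $\Re s\geq1/2+\eps$, with absolute sum $O(C(\pi)^\eps)$. Let $V\geq0$ generate a smooth dyadic partition of unity, let $\widetilde V(z)=\int_0^\infty V(x)x^{z-1}dx$, and put
\[A_{M,\tau}(\pi)=\sum_\fm d(\fm)\lambda_\pi(\fm)N(\fm)^{-1/2-i\tau}V(N(\fm)/M).\]
Apply the approximate functional equation \cite[Theorem~5.3]{IK04} to $L(s,\pi)^4$. Its polar terms are negligible for $\pi\notin\mathcal E$. Sum trivially over the coefficients of $L^4/D$, and separate the smooth weights by Mellin inversion. For $C(\pi)\leq R$ and $\pi\notin\mathcal E$, this gives
\[|L(s,\pi)|^4\ll R^{O(\eps)}\sum_{\substack{M\leq R^{2+O(\eps)}\\ \text{dyadic}}}\int_{|\tau|\leq R^{2\eps}}|A_{M,\tau}(\pi)|\,d\tau+R^{-10}.\]
So it suffices to show, for these $M$ and $\tau$, that
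\begin{equation}\label{goal}
\int_{C(\pi)\leq R,\ \pi\notin\mathcal E}|A_{M,\tau}(\pi)|^2\frac{d\mu_\pi}{C(\pi)}\ll R^{O(\eps)}P .
\end{equation}

\subsection{Switching the Level}
For $v<\infty$ put $\Psi_v=\mathbf 1_{\fo^\times}+4\cdot\mathbf 1_{\varpi\fo^\times}$, omitting the second term if $p\leq2000$. For $v\mid\infty$ put $\Psi_v=u_v$. Define
\[\Psi(y)=|y_{\mathrm{fin}}|^{i\tau}\,V\big(1/(M|y_{\mathrm{fin}}|)\big)\prod_v\Psi_v(y_v).\]
For $\ell\in\A^\times$, define $f_\ell$ and $f'_\ell$ on $G(\A)$ by Lemma~\ref{proj} at infinity. At finite places both are $\mathbf 1_{\ell_v\in\fo}\mathbf 1_{K_0(\ell_v\fo)}$. Write $\mathcal B_\pi$ for the product of the forms \eqref{Bdef}, extended bilinearly, and put
\[I_\pi=\int_{\A^\times}\mathcal B_\pi(f_\ell;\overline\Psi,\Psi)\,V\big(1/(P|\ell|)\big)\,\dx\ell .\]
The integrand is nonnegative and compactly supported.

Suppose $C(\pi)\leq R$. Restrict to the $\ell$ whose finite part is divisible by $\fc(\pi)$ and which satisfy $1/4\leq|\ell_v|_vC_v(\pi)\leq1$ at infinity. The finite newvector and Lemma~\ref{proj}(1) give $\mathcal B_\pi\gg R^{-\eps}|\ell||A_{M,\tau}(\pi)|^2$. Since $P/R$ is large, these $\ell$ have total weight $\gg P/C(\pi)$. Therefore
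\begin{equation}\label{lower}
I_\pi\gg R^{-\eps}|A_{M,\tau}(\pi)|^2/C(\pi).
\end{equation}

The orbital terms of the weighted formula evaluate $f_\ell$ at
\[g=a(y_1)^{-1}n(x)a(\delta^2\xi)w'n(x')a(y_2).\]
If $g$ contributes, choose representatives in $\mathrm{GL}_2(\fo)$ at finite places, and in $\mathrm{SL}_2(F_v)$ near $1$ at infinity. Their lower left entries form an idele $c$. Comparing $g_{21}^2/\det g$ shows that $|c|=D_F|y_1y_2|^{1/2}$. By construction $f_{c/\ell}(g)=f'_\ell(g)$ at every place. The substitution $\ell\mapsto c/\ell$ thus gives
\begin{equation}\label{switch}
\int f_\ell(g)V\Big(\frac1{P|\ell|}\Big)\dx\ell=\int f'_\ell(g)V\Big(\frac{|\ell|}{PD_F|y_1y_2|^{1/2}}\Big)\dx\ell .
\end{equation}

Apply the weighted formula to both sides of \eqref{switch}. Let $I'_\pi$ be the spectral density for the right side. On that side $|\ell|\asymp P/M$. For each $\ell$, both diagonal terms are
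\[\ll\sum_{N(\fm)\asymp M}d(\fm)^2/N(\fm)\ll R^\eps.\]
The relevant sets of $\ell$ have measure $O(R^\eps P)$ and $O(R^\eps M/P)$. Since $M/P\leq R^{O(\eps)}P$, we obtain
\begin{equation}\label{II}
\int I_\pi\,d\mu_\pi=\int I'_\pi\,d\mu_\pi+O(R^{O(\eps)}P).
\end{equation}

\subsection{Mellin Representations}
For $\Re w>0$ and $\Re z_i>1/2$, put
\begin{align*}
\mathcal Z_\pi(w;z_1,z_2)&=\prod_{v<\infty}\sum_{j\geq0}p^{-j(1+w)}e_{v,j},\\
e_{v,j}&=p^j\mathcal B_{\pi_v}\big(\mathbf 1_{K_0(\fp^j)};\Psi_v|\cdot|^{z_1-i\tau},\Psi_v|\cdot|^{z_2+i\tau}\big),\\
\mathcal Y_\pi(w,\kappa)&=\iint\widetilde V(z_1+\kappa)\widetilde V(z_2+\kappa)M^{z_1+z_2+2\kappa}\mathcal Z_\pi(w;z_1,z_2)\frac{dz_1dz_2}{(2\pi i)^2}.
\end{align*}
Mellin inversion gives, on any line $\Re w>0$,
\begin{equation}\label{mel}
\begin{split}
I_\pi&=\int\widetilde V(w)P^w\mathcal A_\pi(w)\mathcal Y_\pi(w,0)\frac{dw}{2\pi i},\\
I'_\pi&=\int\widetilde V(-w)(PD_F)^{-w}\mathcal A'_\pi(w)\mathcal Y_\pi(w,w/2)\frac{dw}{2\pi i}.
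\end{split}
\end{equation}
Here $\mathcal A_\pi(w)=\prod_{v\mid\infty}\int\mathcal B_{\pi_v}(f_\ell;u_v,u_v)|\ell|_v^w\dx\ell$, and $\mathcal A'_\pi(w)$ is the same product with $f'_\ell$ and $u_v|\cdot|_v^{-w/2}$. By Lemma~\ref{proj}(2), both are holomorphic and $O(C_\infty(\pi)^{-1-\Re w})$ for $\Re w\geq-1+\eps$ bounded. Also $\mathcal A_\pi(0)=\mathcal A'_\pi(0)$, because $\int f_\ell\,\dx\ell=\int f'_\ell\,\dx\ell$ for $c\neq0$.

For $\Re z_i\geq0$ we have $e_{v,j}\ll1$, since $\pi_v(\mathbf 1_{K_0(\fp^j)})$ is $\Vol(K_0(\fp^j))$ times an orthogonal projector $\Pi_j$. We have $e_{v,j}=0$ for $j<c(\pi_v)$. If $\pi_v$ is unramified, then
\[e_{v,0}=D_v(1/2+z_1-i\tau,\pi)\,D_v(1/2+z_2+i\tau,\pi).\]

\subsection{The Exceptional Eisenstein Series}
Let $\pi\in\mathcal E$, and keep $\Re z_i=1/2+\eps$. Then $e_{v,0}=1+O(p^{-1-\eps})$. Both local vectors in $e_{v,j}$ lie within $O(p^{-1/2})$ of the spherical vector $W^\circ$, and the projector $\Pi_j-\Pi_0$ annihilates $W^\circ$. Hence $e_{v,j}=e_{v,0}+O(1/p)$. For $\Re w\geq-1+\eps$ it follows that
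\[(1-p^{-1-w})\sum_{j\geq0}p^{-j(1+w)}e_{v,j}=e_{v,0}+\sum_{j\geq1}p^{-j(1+w)}(e_{v,j}-e_{v,j-1})=1+O(p^{-1-\eps}).\]
So $\mathcal Z_\pi/\zeta_F(1+w)$ is holomorphic and bounded there. Move both contours in \eqref{mel} to $\Re w=-1+\eps$. The residues at $w=0$ are equal. The remaining integrals are $O(R^{O(\eps)}M/P)$ and $O(R^{O(\eps)}P)$. Thus $I_\pi-I'_\pi\ll R^{O(\eps)}P$, and \eqref{II} remains true when $\mathcal E$ is removed from both sides.

\subsection{Proof of Theorem \ref{B}}
Let $\pi\notin\mathcal E$, and take $\Re w=b+\eps$ in the formula for $I'_\pi$. For $\Re z_i\geq\eps$, the local factor of $\mathcal Z_\pi$ is $e_{v,0}+O(p^{-2})$ at unramified places, and $O(C_v(\pi)^{-1-b-\eps})$ at ramified places. By (F2),
\[\mathcal Z_\pi=L(1/2+z_1-i\tau,\pi)^4L(1/2+z_2+i\tau,\pi)^4\cdot O\big(C(\pi)^\eps N(\fc(\pi))^{-1-b-\eps}\big),\]
where the last factor is holomorphic in $z_1,z_2$. Move both $z_i$ to $\Re z_i=\eps$. Poles are crossed only for $\pi=\pi_{it}$ with $|t|>R^{3\eps}$, at $z_i=1/2\pm it\pm i\tau$. There $\widetilde V(-w)\widetilde V(z_i+w/2)$ decays faster than any power of $|t|$, so their total contribution is $O(1)$. Cauchy--Schwarz and the admissibility of $b$ now give
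\[\int_{\pi\notin\mathcal E}|I'_\pi|\,d\mu_\pi\ll R^{O(\eps)}(1+M/P)^b\ll R^{O(\eps)}(R^2/P)^b=R^{O(\eps)}P .\]
With \eqref{lower} and \eqref{II}, this proves \eqref{goal}, hence \eqref{step} and Theorem~\ref{B}.\qed

\section{Proof of Theorem \ref{A}}\label{s8}
Fix $0<\rho<1/10$ such that $\zeta_F(u)\neq0$ for $0<|u|\leq5\rho$, and take $\eps$ sufficiently small. Enlarging $Q$ by a factor $O(Q^{O(\eps)})$, we may assume that $\q$ is divisible by the square of a prime, and that $T_v\geq Q^{\eps/4}$ for all $v\mid\infty$.

\subsection{The Fifth Factor}
For $\pi$ of conductor dividing $\q$, put
\[\mathcal L(z,\pi)=L^S(1/2+z,\pi)\prod_{v\mid\q}\alpha_v(z,\pi_v),\qquad\mathcal W(\pi)=\prod_{v\mid\infty}\mathcal W_v(\pi_v).\]
Let $\epsilon_{\mathrm{fin}}$ and $\epsilon_\infty$ be the products of the finite and the infinite root numbers, and let $\gamma_\infty$ be the product of the Archimedean $\gamma$-factors. By Lemma~\ref{fe}, the quotient $\mathcal L(z,\pi)/L(1/2+z,\pi)$ is entire, and
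\[\mathcal L(-z,\pi)=\epsilon_{\mathrm{fin}}\,(D_F^2N(\q))^z\gamma_\infty(1/2-z,\pi)\,\mathcal L(z,\pi).\]
Shifting the contour in $\int\mathcal L(z,\pi)Q^{z/2}e^{z^2}dz/z$ gives
\begin{equation}\label{afe}
\mathcal L(0,\pi)=\int_{(30)}\mathcal L(z,\pi)\Big[Q^{z/2}+\epsilon_{\mathrm{fin}}\frac{(D_F^2N(\q))^z}{Q^{z/2}}\gamma_\infty(1/2-z,\pi)\Big]\frac{e^{z^2}dz}{2\pi iz}.
\end{equation}
For $\pi=\pi_{it}$ there is an additional term $O(Q^{1/2}e^{-|t|})$, from the poles at $z=1/2\pm it$.

Multiply \eqref{afe} by $\epsilon_\infty\mathcal W(\pi)L^S(1/2,\pi)^4$ and integrate over $\pi$. If $L(1/2,\pi)\neq0$, then $\epsilon_\infty=\epsilon_{\mathrm{fin}}$. The integrand on the left is therefore
\[L^S(1/2,\pi)^5\,\mathcal W(\pi)\prod_{v\mid\q}\epsilon_v(\pi)\alpha_v(0,\pi_v).\]
By (F3) and \eqref{localfe} it is nonnegative. On the family of Theorem~\ref{A} it is $\gg Q^{-\eps}L(1/2,\pi)^5$.

On the right, the two Archimedean weights are $\mathcal W\gamma_\infty(1/2,\pi)$ and $\mathcal W\gamma_\infty(1/2-z,\pi)$. Lemma~\ref{param} realizes them with $z_\infty=0$ and $z_\infty=z$. The total error is $Q^{O(1)-K\eps/4}$, which is negligible for large $K$. Expand $L^S(1/2+z,\pi)$, and remove the harmonic weight by (F2). The sum in Theorem~\ref{A} is then
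\[\ll Q^{O(\eps)}\big(|\mathcal N_0(1/2)|+|\mathcal N_1(1/2)|+Q\big),\]
where, with $z_\infty=jz$,
\[\mathcal N_j(s)=\int_{(30)}(D_F^{2j}Q^{1/2})^z\sum_{(\n,\q)=1}\frac{\mathcal M(s,z;\n)}{N(\n)^{1/2+z}}\,\frac{e^{z^2}dz}{2\pi iz}.\]

The function $\mathcal N_j$ is holomorphic in $|s-1/2|\leq\rho$. By \eqref{Gfin}, Lemma~\ref{dyadic} and convexity it is $O(Q^{O(1)})$ there, with an exponent independent of $\eps$. We shall prove that
\begin{equation}\label{final}
\mathcal N_j(s)\ll Q^{1+O(\eta)}\qquad\text{for }\Re s=1/2+\eps,\quad|s-1/2|\leq\rho .
\end{equation}
In the domain $\{|s-1/2|<\rho,\ \Re s<1/2+\eps\}$, the circular arc has harmonic measure $O(\eps)$ at $1/2$. The two-constants theorem then gives $\mathcal N_j(1/2)\ll Q^{1+O(\eta)}$, which proves the theorem.

To prove \eqref{final}, insert Proposition~\ref{recip}. Each resulting term is holomorphic in $\eta\leq\Re z\leq30$, for the dual moment after fixing $\sigma$. We move the $z$-contour separately in each term.

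\subsection{The Residual Terms}
Compute the residues on circles of radius $\eps/4$. On the $\lambda$-circle, $\pi_\lambda$ is allowed, and the quotient of zeta functions is bounded by the choice of $\rho$. Lemmas~\ref{findual} and~\ref{archdual} give
\[\mathcal R(\mathcal H)\ll Q^{O(\eps)}N(\n)^{1/2+\eps},\qquad\mathcal R(\mathcal H^\vee)\ll Q^{1+O(\eps)}N(\n)^{-1/2+4\eps}.\]
On the $u$-circle we have $p^{-1-\eps/4}\leq|U|\leq p^{-1+\eps/4}$. By \eqref{P}, the factor of $E$ at $v\nmid\q\n\infty$ is $1+O(p^{-1-\eps})$. At $v\in S$ it is $O(Q_v^{1+\eps})$, by \eqref{phir} and Lemma~\ref{archmel}. With Lemma~\ref{findual}(1) we obtain
\[\mathcal R_0\ll Q^{1+O(\eps)}N(\n)^{-1/2+4\eps}.\]
Take $\Re z=1+\eta$ for $\mathcal R(\mathcal H)$, and $\Re z=\eta$ for the other two terms. The sums over $\n$ converge, and the total is $O(Q^{1+O(\eta)})$.

\subsection{The Dual Moment}
Put $\mathcal K(z,\sigma)=\sum_{(\n,\q)=1}N(\n)^{-1/2-z}\mathcal H^\vee(\sigma)$. Only the multiples $\n$ of the prime-to-$\q$ part of $\fc(\sigma)$ contribute. Let $\mathfrak d(\fl)$ be the product of the primes dividing both $\q$ and $\fl$. Lemmas~\ref{findual} and~\ref{archdual} give
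\begin{equation}\label{K}
\mathcal K(z,\sigma)\ll Q^{1/2+O(\eta)}\Theta(\sigma)\cdot\begin{cases}C(\sigma)^{-1+2\eps},&\Re z\geq\eta,\\ N(\mathfrak d(\fc(\sigma)))^{1/2}C(\sigma)^{-2-\eta/3},&\Re z\geq1+\eta .\end{cases}
\end{equation}

For $C(\sigma)\leq Q^{1/2}$, take $\Re z=\eta$. Summing Proposition~\ref{dens} over dyadic $R_v$ and over $N(\fl)\ll Q^{1/2}/R$ gives $\int_{C(\sigma)\leq Q^{1/2}}\Theta^2d\mu_\sigma\ll Q^{1+O(\eps)}$. By \eqref{K}, Cauchy--Schwarz and Theorem~\ref{B}, this range contributes
\[\ll Q^{1/2+O(\eta)}\Big(\int\frac{|L(s,\sigma)|^8}{C(\sigma)^{2+\eps}}d\mu_\sigma\Big)^{1/2}\Big(\int_{C(\sigma)\leq Q^{1/2}}\Theta^2d\mu_\sigma\Big)^{1/2}\ll Q^{1+O(\eta)}.\]

For $C(\sigma)>Q^{1/2}$, take $\Re z=1+\eta$. The factor $Q^{z/2}$ and \eqref{K} together give $Q^{1+O(\eta)}$. By Cauchy--Schwarz and Theorem~\ref{B}, it remains to bound
\[\int_{C(\sigma)>Q^{1/2}}\frac{\Theta(\sigma)^2N(\mathfrak d(\fc(\sigma)))}{C(\sigma)^{2+\eta/3}}\,d\mu_\sigma .\]
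In this range $Q^{1/2}\ll RN(\fl)$, so the last factor in Proposition~\ref{dens} is $O(R^{3/2}N(\fl))$. The sum over dyadic $R_v$ converges, and the integral is
\[\ll Q^\eps\sum_\fl\frac{N(\mathfrak d(\fl))}{N(\fl)^{1+\eta/4}}\leq Q^\eps\,\zeta_F(1+\eta/4)\prod_{v\mid\q}3\ll Q^{2\eps}.\]
These bounds also justify the interchanges of sums and integrals. This proves \eqref{final}, and hence the first assertion of Theorem~\ref{A}. The second follows by summing over dyadic $Q_v$ with $\prod_{v\mid\infty}Q_v\ll T$.\qed

\end{document}
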